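# The Hydrodynamic Limit for Large Scale Interacting Systems with Several Conserved Quantities, and Its Breakdown

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the diffusive hydrodynamic limit for all irreducibly quantified reversible interacting systems of finite range on Euclidean lattices with a finite set of states and a product equilibrium measure. The dimension and the number of conserved quantities are arbitrary, and neither the gradient condition nor a spectral gap estimate is assumed. From any initial state, the empirical density stays close to a weak solution of a cross-diffusion system, except with exponentially small probability. From a smooth local equilibrium, it converges to the regular solution for as long as that solution exists. We then show that the law of large numbers does not extend to discontinuous profiles. There is a reversible four-species exclusion process whose macroscopic density remains random when it starts from a product measure with a step profile.

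**Contents.** 1. Introduction. 2. Equilibrium Measures and Closed Forms. 3. The Main Theorems. 4. Key Lemmas. 5. Construction of a Weak Solution. 6. Proof of the Main Theorems.

## 1. Introduction

The hydrodynamic limit is the law of large numbers that derives a deterministic equation for the conserved densities from a microscopic stochastic dynamics. For reversible nongradient models with one conserved quantity, Varadhan's method has established it in many cases. With several conserved quantities, only particular models have been treated.

Bannai, Kametani and Sasada [BKS20] introduced a framework intended to yield such scaling limits for a general class of models. Within it, Bannai and Sasada [BS21] proved Varadhan's decomposition of closed $L^2$-forms under a uniform spectral gap condition. They note that the scaling limit itself is open even for the multi-species exclusion process. The decomposition alone does not settle the question. The expected equation is a strongly coupled parabolic system without a comparison principle, and its coefficients are known only through a variational formula.

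This article has two aims. The first is to prove the hydrodynamic limit for all reversible models in the setting of [BS21]. The second is to show that, with several conserved quantities, it can be false for discontinuous initial profiles.

We now describe the results, postponing the full definitions to §2 and §3. Let $S$ be a finite set of states and $\phi\colon S\times S\to S\times S$ an irreducibly quantified interaction, with conserved quantities $\xi\colon S\to\mathbb Z^{c_\phi}$. The interaction acts along the edges of a finite range lattice, at positive local rates that are reversible for a product measure. On the discrete torus of side $N$, let
$$\Xi^N_t=N^{-d}\sum_x\xi(\eta_x(N^2t))\,\delta_{x/N}.$$
The possible densities form the polytope $\mathcal P=\operatorname{conv}\xi(S)$. With $\lambda(\rho)$ the chemical potential and $\sigma(\rho)$ the conductivity given by Varadhan's variational formula, the expected equation is
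$$\partial_t\rho=\operatorname{div}\bigl(\sigma(\rho)\nabla\lambda(\rho)\bigr).\tag{1.1}$$

**Theorem 1** (= Theorem 3.2). *For every such system, in every dimension, the following hold.*

*(a) $\sigma$ is locally Lipschitz in the interior of $\mathcal P$. Every smooth profile with interior values generates a unique regular solution of (1.1) on a maximal interval $[0,T_*)$, with $T_*>0$.*

*(b) From any initial state and on any finite time interval, $\Xi^N$ is close to a weak solution of (1.1), except with probability exponentially small in $N^d$.*

*(c) From a local equilibrium with a profile as in (a), $\Xi^N$ converges in probability to the regular solution on $[0,T_*)$.*

**Example 1.1.** The multi-species exclusion process is given by $S=\{0,\dots,\kappa\}$ and $\phi(s_1,s_2)=(s_2,s_1)$. Theorem 1 applies when species $i$ and $j$ are exchanged at arbitrary rates $\mathsf c_{ij}=\mathsf c_{ji}>0$, for all $\kappa$ and all $d\ge1$. This is the process of [BS21, Example 1.1]. The rates may also depend on the nearby configuration.

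**Example 1.2.** The generalized exclusion process and the lattice gas with energy are irreducibly quantified [BKS20]. Theorem 1 applies to them for every choice of positive local rates reversible for a product measure.

For the one-component models of [KL99], a merely measurable initial profile suffices. One might therefore expect the regularity required in (c) to be an artifact of the proof. Our second result shows that some such requirement is necessary.

**Theorem 2** (= Theorem 3.3). *There is a reversible finite range four-species exclusion process in dimension one with the following property. When it starts from a product measure with a certain step profile, $\Xi^N_t$ has no deterministic limit, along any subsequence, for all small $t>0$.*

The rates in Theorem 2 can be taken uniformly close to constant rates, for which the limit is the heat equation. Near the discontinuity, a fluctuation of microscopic size selects one of several self-similar solutions, and this choice survives up to the macroscopic scale. In turbulence theory such behaviour is called spontaneous stochasticity. We do not know whether it can occur after a singularity formed from smooth data, and we do not prove that $T_*=\infty$.

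We next discuss earlier work. The entropy and relative entropy methods are due to [GPV88] and [Yau91], and the nongradient method to [Var93] and [Qua92]. One-component nongradient lattice gases were treated in [KLO94, FUY96, VY97], and quantitatively in [FGW26]. Work with several conserved quantities includes colour diffusion [Qua92], the fluctuation-dissipation equation for the lattice gas with energy [Nag03], two-component Brownian particles [Seo18] and the active exclusion process [Eri21]. Regularity of transport coefficients was proved for particular models in [LOV01, Ber02, Nag05, Nag06, GGMN22]. Weak–strong uniqueness by relative entropy is well established for cross-diffusion systems, see [HJ25, GHJ26], and non-uniqueness for systems without full parabolicity appears in [CJSY26, EP26]. We know of no earlier hydrodynamic limit for general interactions, nor of a reversible lattice gas of this kind for which the law of large numbers fails.

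The proof of Theorem 1 extracts from the law of the process a closed form at almost every macroscopic point. This form is orthogonal to the exact forms, so Varadhan's decomposition identifies both the current and the entropy production. The use of entropy dissipation is in the spirit of [FS16]. We need the decomposition at boundary densities and without the additional hypotheses of [BS21], so we include a proof. The main analytic difficulty is the Lipschitz continuity of $\sigma$. As in [LOV01, Ber02], we grade functions by their degree, but a general interaction does not preserve the degree, and we must correct the resulting commutators.

For Theorem 2 we construct a model with two stable self-similar solutions issuing from the same step. Self-similar solutions are a familiar source of non-uniqueness for equations, as in [JS15]. The point here is that the particle system follows each of them, with a probability that does not vanish, through an unbounded number of scales.

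The article proceeds as follows. Section 2 introduces the measures and forms, and Section 3 states the theorems. Section 4 contains the static and analytic results. Section 5 constructs weak solutions from the particle system, and Section 6 proves the two theorems.

## 2. Equilibrium Measures and Closed Forms

In this section we fix the model and define the conductivity. The letters $C$ and $c$ denote positive constants whose values may change.

### 2.1. The Large Scale Interacting System

Following [BS21], an *interaction* on the finite set $S$ is a map $\phi\colon S\times S\to S\times S$ such that $\phi(s_1,s_2)=(s_1',s_2')\ne(s_1,s_2)$ implies $\phi(s_2',s_1')=(s_2,s_1)$. A *conserved quantity* is a function on $S$ whose sum over the two components is preserved by $\phi$. These conditions have integer coefficients, so the conserved quantities modulo constants have an integer-valued basis $\xi\colon S\to\mathbb Z^{c_\phi}$. We assume $c_\phi\ge1$. We write $\xi_x=\xi(\eta_x)$ and call $\xi_\Lambda=\sum_{x\in\Lambda}\xi_x$ the *charge* in $\Lambda$.

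Let $Z\subset\mathbb Z^d\setminus\{0\}$ be a finite symmetric set generating $\mathbb Z^d$, and let $E=\{(x,x+z)\mid x\in\mathbb Z^d,\ z\in Z\}$. The unit vectors are $1_1,\dots,1_d$, and $\tau_x$ is translation by $x$. The configuration $\eta^{x\to y}$ is obtained by applying $\phi$ to $(\eta_x,\eta_y)$, and $\eta^{x,y}$ by exchanging these two states. For $e=(x,y)\in E$ we put $\eta^e=\eta^{x\to y}$ and $\bar e=(y,x)$, and we call $\eta\mapsto\eta^e$ a *move*. The corresponding differences of functions are $\nabla_{x\to y}$, $\nabla_{x,y}$ and $\nabla_e$.

We always assume that $\phi$ is *irreducibly quantified*: on every finite connected graph, any two configurations with the same charge are joined by moves along its edges.

Fix a fully supported probability measure $\nu$ on $S$, and let $\mu$ be its product. The *rates* $(r_e)_{e\in E}$ are a shift-invariant family of positive local functions. We assume that they are *reversible*, meaning that
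$$r_e(\eta)\nu(\eta_x)\nu(\eta_y)=r_{\bar e}(\eta^e)\nu(\eta^e_x)\nu(\eta^e_y)\quad\text{whenever }e=(x,y)\text{ and }\eta^e\neq\eta .$$

The *counts* $n\in\mathbb N^S$ of a finite configuration record how often each state occurs. A *reaction vector* is the change of counts in a move. The reaction vectors form a finite symmetric set, and by irreducibility they generate
$$\mathbb K=\Bigl\{\kappa\in\mathbb Z^S\Bigm|\sum_s\kappa_s=0,\ \sum_s\kappa_s\xi(s)=0\Bigr\}.$$

Let $\Pi(\lambda)=\log\sum_s\nu(s)e^{\lambda\cdot\xi(s)}$ and $\mathcal S(\rho)=\sup_\lambda(\lambda\cdot\rho-\Pi(\lambda))$. The map $\nabla\Pi$ is a diffeomorphism onto the interior of $\mathcal P$, and $\lambda(\rho)$ denotes its inverse. The next lemma is a form of Birch's theorem [Bir63].

**Lemma 2.1.** *For each $\rho\in\mathcal P$ there is exactly one probability measure $\nu_\rho$ on $S$, with $\nu_\rho(\xi)=\rho$, such that $y=\nu_\rho/\nu$ satisfies*
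$$\prod_s y_s^{\kappa_s^+}=\prod_s y_s^{\kappa_s^-}\qquad\text{for all }\kappa\in\mathbb K.\tag{2.1}$$

*Proof.* For interior $\rho$ take $y=e^{\lambda(\rho)\cdot\xi-\Pi(\lambda(\rho))}$, and for boundary $\rho$ take a limit point. Suppose that $\nu'\ne\nu''$ both qualify, with densities $y'$ and $y''$. Rational points are dense in a rational subspace, so some $\kappa\in\mathbb K$ has the same signs and zeros as $\nu'-\nu''$. Then $y'^{\kappa^+}>y''^{\kappa^+}=y''^{\kappa^-}>y'^{\kappa^-}$, contradicting (2.1). ∎

By uniqueness, $\nu_\rho$ is continuous in $\rho$. Let $S_\rho$ be its support, $\mu_\rho$ its product, and $\chi(\rho)$ the covariance matrix of $\xi$ under $\nu_\rho$. By (2.1), the ratio $\mu_\rho(\zeta)/\mu(\zeta)$ depends on $\zeta\in S^\Lambda$ only through its charge. Thus $\mu_\rho$ is reversible, moves do not lead out of $S_\rho$, and a move changes $\mu_\rho$ by a factor bounded uniformly in $\rho$.

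### 2.2. Closed Forms and the Conductivity

Fix $\rho\in\mathcal P$. We write $\bar\xi=\xi-\rho$, and we use $E_\rho$, $\langle\cdot,\cdot\rangle$, $\|\cdot\|$ and $\pi^\Lambda$ for the expectation, inner product, norm and conditional expectation on $\Lambda$ under $\mu_\rho$.

**Definition 2.2.** A *closed form* is a function $\omega(\eta,\eta')$, defined for $\mu_\rho$-almost every $\eta$ and every finite charge-preserving modification $\eta'$ of $\eta$, such that:

- $\omega$ is shift-invariant;
- $\omega(\eta,\eta')+\omega(\eta',\eta'')=\omega(\eta,\eta'')$;
- the functions $\omega_e(\eta)=\omega(\eta,\eta^e)$ belong to $L^2(\mu_\rho)$.

These are the shift-invariant closed $L^2$-forms of [BS21]. For $\zeta,\zeta'\in S_\rho^\Lambda$ of equal charge, let $\omega^\Lambda(\zeta,\zeta')$ be the average of $\omega$ over the configuration outside $\Lambda$. Conversely, by martingale convergence, an additive and shift-invariant family $(\omega^\Lambda)$ defines a closed form if it is compatible with such averaging and $\sup_\Lambda\|\omega^\Lambda_e\|<\infty$.

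We put $\omega_{x,y}=\omega(\eta,\eta^{x,y})$ and $\omega_{x\to y}=\omega(\eta,\eta^{x\to y})$. We also put
$$\mathcal E_\rho(\omega,\omega')=\frac12\sum_{z\in Z}E_\rho\bigl[r_{(0,z)}\omega_{(0,z)}\omega'_{(0,z)}\bigr],\qquad \mathcal E_\rho(\omega)=\mathcal E_\rho(\omega,\omega).$$
An exchange along an edge is a bounded sequence of moves, and exchanges preserve $\mu_\rho$. Following a path from $x$ to $y$ therefore gives the moving particle estimate, uniformly in $\rho$:
$$\|\omega_{x,y}\|+\|\omega_{x\to y}\|\le C|x-y|\,\mathcal E_\rho(\omega)^{1/2}.\tag{2.2}$$

For a local function $f$, the *exact form* $\partial\Gamma_f$ is the increment of the formal sum $\Gamma_f=\sum_x\tau_xf$. For $a\in\mathbb R^{c_\phi\times d}$ with columns $a_i$, the *linear form* $\omega^a$ is the increment of $\sum_x(ax)\cdot\xi_x$.

**Definition 2.3.** The *conductivity* $\sigma(\rho)$ is the symmetric operator on $\mathbb R^{c_\phi\times d}$ given by
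$$a\cdot\sigma(\rho)a=\inf_{f\text{ local}}\mathcal E_\rho(\omega^a+\partial\Gamma_f).$$

The *slope* $\mathfrak g(\omega)$ is the matrix with columns $E_\rho[\omega_{0,1_i}\bar\xi_0]$. Direct computation gives $\mathfrak g(\omega^a)=\chi a$. It also gives $\mathfrak g(\partial\Gamma_f)=0$, since $\sum_xE_\rho[\tau_xf\,(\bar\xi_{1_i}-\bar\xi_0)]=0$.

**Lemma 2.4.** *Uniformly on $\mathcal P$, we have $c\,a\cdot\chi a\le a\cdot\sigma a\le C\,a\cdot\chi a$.*

*Proof.* For the upper bound take $f=0$. For the lower bound let $\omega=\omega^a+\partial\Gamma_f$. Then $a\cdot\chi a=a\cdot\mathfrak g(\omega)\le C(a\cdot\chi a)^{1/2}\mathcal E_\rho(\omega)^{1/2}$ by (2.2). ∎

## 3. The Main Theorems

In this section we specify the notions of solution and state the results. Let $\Omega$ be the torus $\mathbb T^d$ or an open cube.

**Definition 3.1.** A *weak solution* on $[0,T]\times\Omega$ is a measurable function $\rho$ with values in $\mathcal P$, weakly continuous in time, for which there is a measurable $p$ with values in $\mathbb R^{c_\phi\times d}$ such that, in the sense of distributions,
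$$\nabla\rho=\chi(\rho)p,\qquad\partial_t\rho=\operatorname{div}(\sigma(\rho)p),\qquad\int_0^T\!\!\int_\Omega p\cdot\sigma(\rho)p<\infty.$$
A weak solution on $\mathbb T^d$ is *regular* if it takes values in the interior of $\mathcal P$ and both $\rho$ and $\nabla\rho$ are continuous on $[0,T]\times\mathbb T^d$.

By Lemma 2.4, $\sigma(\rho)p$ does not depend on the choice of $p$. For a regular solution $p=\nabla\lambda(\rho)$, and the equation is (1.1).

Let $\eta(\cdot)$ be the Markov process on $S^{(\mathbb Z/N\mathbb Z)^d}$ with generator $\sum_er_e\nabla_e$, and let $\mathbb P$ be its law. For a scale $L\le N$ we put
$$\Xi^L_t=L^{-d}\sum_x\xi(\eta_x(L^2t))\,\delta_{x/L}.$$
Choose $H_j\in C_c^\infty(\Omega;\mathbb R^{c_\phi})$ dense in the unit ball of $C_0(\Omega;\mathbb R^{c_\phi})$, and let
$$\operatorname{dist}(\Xi,\Xi')=\sup_{t\le T}\sum_j2^{-j}|\langle\Xi_t-\Xi'_t,H_j\rangle|.$$
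We write $\operatorname{Ent}(\cdot|\cdot)$ for relative entropy.

**Theorem 3.2.** *Let $\phi$ be irreducibly quantified, let the rates be reversible, and let $\Omega=\mathbb T^d$.*

*(a) $\sigma$ is locally Lipschitz in the interior of $\mathcal P$. Each smooth $\rho_0$ with interior values is the initial datum of a regular solution on $[0,T]$ for some $T>0$. A regular solution is determined by its initial datum.*

*(b) For all $T,\varepsilon>0$ there is $c>0$ such that, for all large $N$ and all initial laws,*
$$\mathbb P\bigl(\operatorname{dist}(\Xi^N,\rho)>\varepsilon\text{ for every weak solution }\rho\bigr)\le e^{-cN^d}.$$

*(c) Let $\bar\rho$ be a regular solution on $[0,T]$, and let $\psi^N=\bigotimes_x\nu_{\bar\rho(0,x/N)}$. If the initial laws $m^N$ satisfy $\operatorname{Ent}(m^N|\psi^N)=o(N^d)$, then $\operatorname{dist}(\Xi^N,\bar\rho)\to0$ in probability.*

For the second theorem, let $d=1$ and $S=\{\pm1\}^2$. Let $\phi$ be the exchange and $\nu$ the uniform measure, and take $\xi(s)=(s_1s_2,s_1,s_2)$.

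**Theorem 3.3.** *There are an integer $R$ and reversible rates on $Z=\{z\mid1\le|z|\le R\}$ with the following property. Start the process from $\bigotimes_x\nu_{\rho_0(x/N)}$, where $\rho_0=(-\frac12,0,0)$ on $[-\frac12,0)$ and $\rho_0=(\frac12,0,0)$ on $[0,\frac12)$. Then for every sufficiently small $t>0$ there are $H\in C^\infty(\mathbb T;\mathbb R^3)$ and $c>0$ such that, for all large $N$,*
$$\mathbb P\bigl(\langle\Xi^N_t,H\rangle\ge c\bigr)\ge c\qquad\text{and}\qquad\mathbb P\bigl(\langle\Xi^N_t,H\rangle\le-c\bigr)\ge c.$$
*The ratio of the largest rate to the smallest can be taken arbitrarily close to $1$.*

## 4. Key Lemmas

In this section we prove the decomposition of closed forms, the Lipschitz continuity of $\sigma$, and the basic properties of regular solutions. The stochastic process plays no role here.

### 4.1. Decomposition of Closed Forms

We fix $\rho\in\mathcal P$ and replace $S$ by $S_\rho$.

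**Proposition 4.1.** *For every closed form $\omega$ there is $a$ such that $\omega-\omega^a$ lies in the $\mathcal E_\rho$-closure of the exact forms.*

This is the theorem of [BS21] when $\nu_\rho$ has full support, the uniform spectral gap condition holds, and either $d\ge2$ or $\phi$ is simple. We follow the same averaging construction, which goes back to [Var93], with the next two lemmas in place of the spectral gap.

**Lemma 4.2.** *For every closed form $\omega$ there is $a$ such that $\omega'=\omega-\omega^a$ satisfies $\|\omega'_{0,y}\|+\|\omega'_{0\to y}\|=o(|y|)$ as $|y|\to\infty$.*

*Proof.* Fix $i$, and write $j$ for the site $j1_i$. Let $b(s)=E_\rho[\omega_{0,1}\mid\eta_0=s]$. By antisymmetry, $E_\rho[\omega_{0,1}\mid\eta_1=s]=-b(s)$, and $b$ has mean zero. We claim that
$$\|\omega_{0,n}-n(b(\eta_0)-b(\eta_n))\|=o(n).\tag{4.1}$$
Realize the exchange of $0$ and $n$ by carrying the state $\eta_0$ to $n$ through adjacent exchanges, and then carrying $\eta_n$ back to $0$. Every intermediate configuration has law $\mu_\rho$. Hence replacing $\omega_{0,1}$ by a local function within $\varepsilon$ of it changes the resulting sum by at most $2n\varepsilon$ in norm. After this replacement and conditionally on $\eta_0$, the terms of the first pass have a bounded range of dependence and a common mean. The same holds for the second pass, conditionally on $\eta_n$. The law of large numbers gives (4.1).

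Suppose that $\phi(s_1,s_2)=(s_1',s_2')\neq(s_1,s_2)$. Consider the event that an edge $e$ carries $(s_1,s_2)$ and its translate by $n1_i$ carries $(s_1',s_2')$. On this event, exchanging the two pairs has the same effect as two moves. Thus (4.1) gives
$$n\bigl(b(s_1)+b(s_2)-b(s_1')-b(s_2')\bigr)=o(n).$$
So $b$ annihilates the reaction vectors, hence all of $\mathbb K$, and therefore $b=a_i\cdot\bar\xi$ for some $a_i$.

With this choice of $a$, the function $b$ associated with $\omega'$ vanishes, and (4.1) proves the assertion for exchanges along the axes. A general exchange is a product of boundedly many of these. The map $\eta\mapsto\eta^{0\to y}$ is a move conjugated by an exchange. ∎

**Lemma 4.3.** *For each $\varepsilon>0$ there is $C_\varepsilon$ such that the following holds whenever $V=|\Lambda|$ is large. If $F\colon S^\Lambda\to\mathbb R$ satisfies $\|\nabla_{x,y}F\|\le1$ and $\|\nabla_{x\to y}F\|\le1$ for all distinct $x,y\in\Lambda$, then there is a function $G$ such that*
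$$\mu_\rho\bigl(|F-G(\xi_\Lambda)|>C_\varepsilon\sqrt V\bigr)\le\varepsilon.$$

*Proof.* Let $\bar F(n)$ be the average of $F$ over permutations of the sites, viewed as a function of the counts. The random transposition generator $\sum_{\{x,y\}}\nabla_{x,y}$ has spectral gap $V$ by [DS81], so $\|F-\bar F\|^2\le V$. By convexity, $\|\nabla_{x\to y}\bar F\|\le1$.

Let $B_K=\{n\mid|n-V\nu_\rho|\le K\sqrt V\}$, and fix $K$ so that $B_K$ has probability at least $1-\varepsilon/2$. On any $B_{K'}$ with $K'$ fixed, the multinomial weights are mutually comparable, and each pair of states occurs at $(x,y)$ with conditional probability bounded below. Hence, for every reaction vector $\kappa$,
$$E_\rho\bigl[1_{B_{K'}}(\bar F(n+\kappa)-\bar F(n))^2\bigr]\le C.$$

Let $G$ be the uniform average of $\bar F$ over the points of $B_{2K}$ with given charge, and let $k$ be the rank of $\mathbb K$. For $n\in B_K$, this average involves at least $cV^{k/2}$ points $n+\kappa$, with $\kappa\in\mathbb K$ and $|\kappa|\le3K\sqrt V$. There are at most $CV^{k/2}$ such vectors $\kappa$. Write each of them, once and for all, as a sum of at most $C\sqrt V$ reaction vectors. The Cauchy–Schwarz inequality along these paths gives $E_\rho[1_{B_K}(\bar F-G)^2]\le CV$. Chebyshev's inequality concludes the proof. ∎

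*Proof of Proposition 4.1.* We may assume that $\omega$ itself satisfies the conclusion of Lemma 4.2. Let $\Lambda=[-L,L]^d$ and $\Sigma=[-2L,2L]^d$. Choose $F$ on $S^\Sigma$ with $F(\zeta')-F(\zeta)=\omega^\Sigma(\zeta,\zeta')$. All its gradients $\nabla_{x,y}F$ and $\nabla_{x\to y}F$ have norm $o(L)$, uniformly in $x,y$.

Fix $\varepsilon>0$. By Lemma 4.3, after subtracting a function of $\xi_\Sigma$, we have $\mu_\rho(|F|>\varepsilon L^{1+d/2})\le\varepsilon$ for large $L$. Let $h$ be $F$ truncated at the levels $\pm\varepsilon L^{1+d/2}$. For $e\subset\Sigma$ we have $|\nabla_eh|\le|\nabla_eF|$, and $\nabla_eh=\nabla_eF=\pi^\Sigma\omega_e$ outside an event of probability $C\varepsilon$. The squares of the conditional expectations of $\omega_e$ are uniformly integrable. Hence, for $e\subset\Lambda$,
$$\|\nabla_e\pi^\Lambda h-\pi^\Lambda\omega_e\|\le\delta(\varepsilon),\tag{4.2}$$
where $\delta(\varepsilon)\to0$ as $\varepsilon\to0$, uniformly in $L$ and $e$.

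Now let $e$ have exactly one endpoint $x$ in $\Lambda$. For $y\in\{x\}\cup(\Sigma\setminus\Lambda)$ put
$$u_y=\pi^{(\Lambda\setminus\{x\})\cup\{y\}}h-\pi^{\Lambda\setminus\{x\}}h.$$
These functions are orthogonal, with $\sum_y\|u_y\|^2\le\|h\|^2$, and $\|u_x\|\le\|u_y\|+\|\nabla_{x,y}h\|$. Averaging over $y$ gives
$$\|\nabla_e\pi^\Lambda h\|\le C\|u_x\|\le CL^{-d/2}\|h\|+o(L)\le C\varepsilon L+o(L).\tag{4.3}$$

Take $f=|\Lambda|^{-1}\pi^\Lambda h$. Then $\nabla_e\Gamma_f$ is $|\Lambda|^{-1}$ times a sum of translates of the terms in (4.2) and of $O(L^{d-1})$ terms as in (4.3). By martingale convergence, the contribution of the translates of $\pi^\Lambda\omega_e$ tends to $\omega_e$. Thus $\limsup_L\|\nabla_e\Gamma_f-\omega_e\|\le\delta(\varepsilon)+C\varepsilon$, and $\varepsilon$ was arbitrary. ∎

### 4.2. Lipschitz Continuity of the Conductivity

In this subsection $\rho$ ranges over a compact subset of the interior of $\mathcal P$, and all constants are uniform on that set.

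**Proposition 4.4.** *The conductivity is locally Lipschitz in the interior of $\mathcal P$.*

We fix $a$ and study $a\cdot\sigma a$. Dimension one requires a separate argument.

*Proof for $d=1$.* For nearby $\rho,\rho'$, write $\nu_{\rho'}=(1-\varepsilon)\nu_\rho+\varepsilon\nu^*$, with $\nu^*$ a probability measure and $\varepsilon\le C|\rho-\rho'|$. Sample $\eta$ from $\mu_\rho$. Between each pair of consecutive sites, independently insert a run of *marked* sites. The run has length $n$ with probability $(1-\varepsilon)\varepsilon^n$, and its states are independent with law $\nu^*$. Call the result $\eta'$, indexed so that $\eta_j$ sits at position $x_j$ and $x_0=0$.

Then $\eta'$ with its marks is an i.i.d. sequence with state law $\nu_{\rho'}$, conditioned on the origin being unmarked. Before this conditioning, the marks are independent given $\eta'$, and each has conditional probability at most $C\varepsilon$.

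Given $\omega'=\omega^a+\partial\Gamma_{f'}$, define $\omega(\eta,\tilde\eta)$ as the average of $\omega'(\eta',\tilde\eta')$ over the insertions, using the same insertions for both configurations. Since $x_j$ has mean $j/(1-\varepsilon)$, we have
$$\omega=(1-\varepsilon)^{-1}\omega^a+\partial\Gamma_f,$$
where the local function $f(\eta)$ is the average of $\sum_{0\le x<x_1}\tau_xf'(\eta')$.

Let $e=(0,z)$. By Jensen's inequality, $E_\rho[r_e\omega_e^2]$ is at most the expectation of $r_e(\eta)\,\omega'_{0\to x_z}(\eta')^2$. If there is no mark in a fixed neighbourhood of the origin, this quantity equals $r_e(\eta')\omega'_e(\eta')^2$. Otherwise we sum over the values $n$ of $x_z$ and use (2.2). This gives
$$(1-\varepsilon)E_\rho[r_e\omega_e^2]\le E_{\rho'}[r_e\omega_e'^2]+C\sum_{|n|\ge|z|}|n|^C(C\varepsilon)^{\max(1,|n|-|z|)}\,\mathcal E_{\rho'}(\omega').$$
Hence $a\cdot\sigma(\rho)a\le(1+C\varepsilon)\,a\cdot\sigma(\rho')a$. The roles of $\rho$ and $\rho'$ are symmetric. ∎

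For the rest of the subsection let $d\ge2$. Let $E_x$ denote integration over $\eta_x$, and put
$$D_x=1-E_x,\qquad D_I=\prod_{x\in I}D_x,\qquad\mathcal N=\sum_xD_x,\qquad\|g\|_1^2=\langle g,(1+\mathcal N)g\rangle.$$
A function has *degree* $k$ if $\mathcal Ng=kg$. Exchanges and the projections $D_I$ commute with $\mathcal N$. An operator acting on finitely many sites commutes with all other $D_x$, so it is bounded for $\|\cdot\|_1$. Below, $b$ ranges over nearest neighbour bonds, and $\nabla_b$ is the exchange gradient.

**Lemma 4.5** (Hardy Inequality). *Let $I\subset\mathbb Z^d$ have three points, and let $\varepsilon>0$. There is $C_\varepsilon$ such that every local function $F$ of degree $k$ satisfies*
$$\sum_x\|D_{I+x}F\|^2\le(C_\varepsilon+\varepsilon k^2)\sum_b\|\nabla_bF\|^2.$$

*Proof.* Join two three-point sets $J$ and $J^b$ when they differ by an exchange along $b$. The function $\Psi(J)=\|D_JF\|$ has finite support, and $|\Psi(J^b)-\Psi(J)|\le\|D_J\nabla_bF\|$.

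The sets $\{0,1_1+y,-1_1-y'\}$ with $y,y'\in\mathbb N^d$ form a copy of the graph $\mathbb N^{2d}$, which is transient. Joining $I$ to this copy by a finite path, we obtain a unit flow $\theta$ of finite energy from $I$ to infinity. Consequently
$$\Psi(I+x)\le\sum_{(J,b)}|\theta(J,b)|\,\|D_{J+x}\nabla_{b+x}F\|.$$
Remove finitely many edges, including the initial path, so that the remaining energy is at most $\varepsilon/6$. After squaring and summing over $x$, the removed edges contribute at most $C_\varepsilon\sum_b\|\nabla_bF\|^2$.

For the remaining edges we use the Cauchy–Schwarz inequality. These edges satisfy $0\in J$, so a given pair $(J',b')$ is a translate of at most three of them. Finally, $\sum_{J'\cap b'\ne\emptyset}\|D_{J'}g\|^2\le k^2\|g\|^2$ for $g$ of degree $k$. ∎

We now pass to finite volume. For a cube $\Lambda$, let $F$ minimize
$$\frac1{2|\Lambda|}\sum_eE_\rho[r_e\omega_e^2],\qquad\omega_e=\omega^a_e+\nabla_eF,$$
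over functions on $S^\Lambda$. Here and below, $e$ ranges over the edges that meet $\Lambda$. Call the minimum $\sigma_\Lambda$. The minimizer is unique up to a constant, because a local function invariant under all exchanges is constant. Hence $\sigma_\Lambda$ is smooth in $\rho$.

As $\Lambda$ grows, $\sigma_\Lambda\to a\cdot\sigma a$. For the upper bound, test with the sum of those translates of a local $f$ that depend only on $\Lambda$. For the lower bound, take $f=F/|\Lambda|$ in Definition 2.3 and use Jensen's inequality. Minimality gives
$$\sum_e\|\omega_e\|^2\le C|\Lambda|,\qquad\sum_e\langle r_e\omega_e,\nabla_eG\rangle=0\quad\text{for all }G\colon S^\Lambda\to\mathbb R.\tag{4.4}$$
Put $X=\sum_e\|\omega_e\|_1^2$.

Let $A$ be an operator on functions on $S$ such that $A1=0$ and $A\bar\xi$ is an affine function of $\xi$. We will use
$$Ag=g-\nu_\rho(g)\qquad\text{and}\qquad Ag=\nu_\rho\bigl((\theta\cdot\bar\xi)g\bigr),\quad|\theta|\le1.$$
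Let $A_x$ be $A$ acting at the site $x$. Fix a set $Q\ni0$ of $m+1$ sites. Put $\hat\xi=\chi^{-1}\bar\xi$ and
$$\mathsf k=\tfrac12A(\bar\xi\otimes\bar\xi)-\bar\xi\otimes A\bar\xi.$$
With $E_{x+Q}$ denoting integration over the sites of $x+Q$, define
$$C_xg=\bigl(\nu_\rho(\mathsf k)-\mathsf k(\eta_x)\bigr):E_{x+Q}\Bigl[\hat\xi_x\otimes\frac1m\sum_{y\in Q\setminus\{0\}}\hat\xi_{x+y}\;g\Bigr],\qquad T=\sum_x(A_x+C_x).$$
Then $T$ preserves the functions on $S^\Lambda$. Moreover, with $C$ independent of $m$,
$$C_x=D_xC_xD_x,\qquad\|C_xg\|\le Cm^{-1/2}\|D_xg\|.\tag{4.5}$$

The correction $C_x$ is designed for quadratic polynomials of the charge. Let $W\supset x+Q$, and let $P$ be a polynomial of degree at most two in $\xi_W$. Taylor expansion in $\bar\xi_x$ gives $A_xP=P'(\xi_W)\cdot A\bar\xi(\eta_x)+P'':\mathsf k(\eta_x)$. The expectation in $C_xP$ equals $P''$. Therefore
$$(A_x+C_x)P=P'(\xi_W)\cdot A\bar\xi(\eta_x)+P'':\nu_\rho(\mathsf k).\tag{4.6}$$

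**Lemma 4.6** (Commutator Estimate). *For fixed $m$ and every $\varepsilon>0$,*
$$\Bigl|\sum_e\langle r_e\omega_e,T\omega_e\rangle\Bigr|\le\varepsilon X+C_\varepsilon|\Lambda|.$$

*Proof.* Let $B_e=\nabla_eT-T\nabla_e$. By (4.4) with $G=TF$, and since $T\omega^a_e$ is bounded, it suffices to estimate $\sum_e\langle r_e\omega_e,B_eF\rangle$.

Only the sites in $U=\{x\mid(x+Q)\cap e\ne\emptyset\}$ contribute to $B_e$. So $B_e$ acts on a finite connected set $W$ containing $U+Q$, and we may assume $|W|\ge3$. Sum (4.6) over $x\in U$. Since $A\bar\xi$ is conserved and $e\subset U$, the result is invariant under the move $e$. Hence $B_e$ annihilates all polynomials of degree at most two in $\xi_W$.

These polynomials are exactly the functions $g$ on $S^W$ with $\nabla_{e'}g=0$ for all edges $e'\subset W$ and $D_Ig=0$ for all three-point sets $I\subset W$. Indeed, such a $g$ is symmetric and has no components of degree above two, so it is a quadratic polynomial in the counts. For a reaction vector $\kappa$, the affine function $g(n+\kappa)-g(n)$ vanishes at all counts that contain the two reacting states. These counts affinely span the hyperplane $\sum_sn_s=|W|$. So $g$ is constant in the directions of $\mathbb K$, as required.

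By linear algebra, there are operators $B_{e,e'}$ and $B_{e,I}$ acting on $W$ such that
$$B_e=\sum_{e'\subset W}B_{e,e'}\nabla_{e'}+\sum_{I\subset W,\ |I|=3}B_{e,I}D_I.$$
They can be chosen shift-invariant. They can also be chosen locally bounded in $\rho$, because the common kernel does not depend on $\rho$. By (4.4), the first sum contributes $O(|\Lambda|)$.

For the second sum, let $F_k$ be the component of $F$ of degree $k$, and note that $\|B_{e,I}^*(r_e\omega_e)\|_1\le C\|\omega_e\|_1$. The Cauchy–Schwarz inequality and Lemma 4.5 bound its contribution by
$$CX^{1/2}\Bigl(\sum_{e,I,k}\frac{\|D_IF_k\|^2}{1+k}\Bigr)^{1/2}\le CX^{1/2}\Bigl(C_\varepsilon\sum_b\|\nabla_bF\|^2+\varepsilon\sum_b\|\nabla_bF\|_1^2\Bigr)^{1/2}.$$
Each $\nabla_b$ is a finite sum of nearby gradients $\nabla_e$ followed by local operators. The two sums over $b$ are therefore at most $C|\Lambda|$ and $C(X+|\Lambda|)$ respectively. Young's inequality gives the assertion after renaming $\varepsilon$. ∎

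*Proof of Proposition 4.4 for $d\ge2$.* First take $A_x=D_x$. Suppose that $r_e$ does not depend on $\eta_x$. Then $\langle r_e\omega_e,D_x\omega_e\rangle=E_\rho[r_e(D_x\omega_e)^2]$, and (4.5) gives
$$|\langle r_e\omega_e,C_x\omega_e\rangle|\le Cm^{-1/2}\|D_x\omega_e\|^2.$$
The boundedly many other sites contribute $O(\|\omega_e\|^2)$. For $m$ large we obtain $\sum_e\langle r_e\omega_e,T\omega_e\rangle\ge cX-C|\Lambda|$. Lemma 4.6 then gives $X\le C|\Lambda|$.

By minimality, the derivative of $\sigma_\Lambda$ with respect to $\lambda$ in the direction $\theta$ is
$$\frac1{2|\Lambda|}\sum_e\sum_xE_\rho\bigl[(\theta\cdot\bar\xi_x)\,r_e\omega_e^2\bigr].$$
Now take $A_xg=E_x[(\theta\cdot\bar\xi_x)g]$. If $r_e$ does not depend on $\eta_x$, then writing $\omega_e=E_x\omega_e+D_x\omega_e$ and using (4.5) gives
$$E_\rho\bigl[(\theta\cdot\bar\xi_x)r_e\omega_e^2\bigr]=2\langle r_e\omega_e,(A_x+C_x)\omega_e\rangle+O(\|D_x\omega_e\|^2).$$
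The other sites again contribute $O(\|\omega_e\|^2)$. By Lemma 4.6 and the bound on $X$, the derivative is bounded uniformly in $\Lambda$. Letting $\Lambda$ grow proves the proposition. ∎

### 4.3. Regular Solutions

In this subsection $\Omega=\mathbb T^d$.

**Proposition 4.7.** *Let $\bar\rho$ be a regular solution and $\rho$ a weak solution with the same initial datum. Suppose that, for all $t$,*
$$\int\mathcal S(\rho_t)+\int_0^t\!\!\int p\cdot\sigma(\rho)p\le\int\mathcal S(\rho_0).\tag{4.7}$$
*Then $\rho=\bar\rho$.*

*Proof.* In this proof a bar denotes evaluation at $\bar\rho$. Put $a=\nabla\bar\lambda$ and $v=\rho-\bar\rho$. Since $\Pi''$ is bounded,
$$h(t)=\int\bigl(\mathcal S(\rho)-\bar\lambda\cdot\rho+\Pi(\bar\lambda)\bigr)\ge c\int|v|^2.$$
Both solutions are bounded and lie in $L^2_tH^1\cap H^1_tH^{-1}$. So the chain rule, justified by mollifying in time, applies to the smooth expression $\bar\lambda\cdot\rho-\Pi(\bar\lambda)$. Together with (4.7), it gives $h(t)\le\int_0^t\!\int\mathfrak r$, where
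$$\mathfrak r=-p\cdot\sigma p+a\cdot\sigma p+\bar\sigma a\cdot\nabla(\bar\chi^{-1}v),\qquad\nabla(\bar\chi^{-1}v)=\bar\chi^{-1}\bigl(\chi p-\bar\chi a-\Pi'''(\bar\lambda)[a,\bar\chi^{-1}v]\bigr).$$

Choose $\delta>0$ smaller than the distance from the range of $\bar\rho$ to $\partial\mathcal P$. Where $|v|\le\delta$, Taylor's formula and the symmetry of $\Pi'''$ give $\nabla(\bar\chi^{-1}v)=\bar\chi^{-1}\chi(p-a)+O(|v|^2)$. By Proposition 4.4 and Lemma 2.4,
$$\mathfrak r=-(p-a)\cdot\sigma(p-a)+(p-a)\cdot(\chi\bar\chi^{-1}\bar\sigma-\sigma)a+O(|v|^2)\le C|v|^2.$$
Where $|v|>\delta$, Lemma 2.4 gives $|\chi p|+|\sigma p|\le C(p\cdot\sigma p)^{1/2}$. Hence $\mathfrak r\le C\le C'|v|^2$ there as well. Gronwall's lemma shows that $h=0$. ∎

**Proposition 4.8.** *Every smooth $\rho_0$ with interior values is the initial datum of a regular solution on some interval $[0,T]$.*

*Proof.* We use the Schauder estimate for strongly parabolic linear systems in divergence form (see [DZ15]). If the coefficients belong to $C^{\alpha/2,\alpha}$ and the initial datum is smooth, there is a unique solution. Its $C^{(1+\alpha)/2,1+\alpha}$ norm for $T\le1$ is bounded in terms of these data and the ellipticity constant.

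Let $w(0)=\rho_0$ and $\|w-\rho_0\|_{C^{\alpha/2,\alpha}}\le\varepsilon$, and consider
$$\partial_t\rho=\operatorname{div}\bigl(\sigma(w)\chi(w)^{-1}\nabla\rho\bigr),\qquad\rho(0)=\rho_0.$$
The coefficients are Hölder continuous by Proposition 4.4. In the unknown $\chi(\rho_0)^{-1/2}\rho$, the leading coefficient is close to the positive definite operator $\chi(\rho_0)^{-1/2}\sigma(\rho_0)\chi(\rho_0)^{-1/2}$. So the estimate applies for small $\varepsilon$, and it gives $\|\rho-\rho_0\|_{C^{\alpha/2,\alpha}}\le CT^{1/2}$. For small $T$, the map $w\mapsto\rho$ is a continuous compact map of this closed convex set into itself. Any fixed point is a regular solution. ∎

## 5. Construction of a Weak Solution

In this section we show that every behaviour of the process that is not exponentially unlikely is described by a weak solution. For Theorem 3.3 we must also observe the process at scales much smaller than $N$.

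We consider sequences $N$ and $L\to\infty$ of one of two types:

- **(I)** $L=N$ and $\Omega=\mathbb T^d$;
- **(II)** $\Omega=(-\ell,\ell)^d$ is fixed and $N\ge4\ell L$.

We assume that the initial law is at most $e^{C_1L^d}\psi$. Here $\psi$ is a product measure with chemical potentials $\lambda_x$ satisfying
$$|\lambda_x-\lambda_y|\le1\ \text{ on edges},\qquad L^{2-d}\sum_{e=(x,y)}\|r_e\|_\infty|\lambda_x-\lambda_y|^2\le C_1.\tag{5.1}$$
In case (I) this always holds with $\psi=\mu$. We call a sequence of events $B$ *admissible* if $\log\mathbb P(B)=o(L^d)$.

**Proposition 5.1.** *Let $B$ be admissible. Along a subsequence, there are admissible events $B'\subset B$ and a weak solution $\rho$ on $[0,T]\times\Omega$ such that $\operatorname{dist}(\Xi^L,\rho)\to0$ uniformly on $B'$. Let $m_t$ be the law of $\eta(L^2t)$ given $B'$. Then, for all $t\le T$,*
$$\limsup L^{-d}\operatorname{Ent}(m_t|\psi)+\int_0^T\!\!\int_\Omega p\cdot\sigma p\le C_2,\tag{5.2}$$
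*where $C_2$ depends only on $C_1$, $T$ and $\xi$. In case (I) we also have*
$$\int\mathcal S(\rho_t)+\int_0^t\!\!\int p\cdot\sigma p\le\limsup N^{-d}\operatorname{Ent}(m_0|\mu).\tag{5.3}$$

The proof occupies the rest of this section.

### 5.1. Entropy Estimates

Let $B$ be any admissible sequence, and put $\mathbb Q=\mathbb P(\cdot|B)$. We regard the edge of each jump as part of the trajectory, and we measure time in units of $L^2$. Let $m_t=g_t\mu$ be the law at time $t$ under $\mathbb Q$. Let $q_t(\eta,e)$ be the expected number of jumps per unit time from $\eta$ along $e$, and put $k_t(\eta,e)=L^2m_t(\eta)r_e(\eta)$. For every function $G$,
$$\frac d{dt}m_t(G)=\sum_{\eta,e}q_t\nabla_eG.$$

Put $\mathfrak h(u)=u\log u-u+1$ and $J_t=\sum_{\eta,e}k_t\mathfrak h(q_t/k_t)$. Girsanov's formula [Léo12] expresses the entropy of $\mathbb Q$ as an initial entropy plus the expected integral of the $\mathbb P$-intensities times $\mathfrak h$ of the ratio of intensities. By Jensen's inequality,
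$$\int_0^TJ_t\,dt\le\operatorname{Ent}(\mathbb Q|\mathbb P)=o(L^d).$$
Young's inequality gives, for any function $y(\eta,e)$ and any $K>0$,
$$\sum qy\le KJ+K\sum k\,(e^{y/K}-1).\tag{5.4}$$
Define
$$I(t)=2L^{2-d}\int_0^t\sum_eE_\mu\bigl[r_e(\nabla_e\sqrt{g_s})^2\bigr]ds.$$

**Lemma 5.2.** *For all $t\le T$ and fixed $K>1$,*
$$L^{-d}\operatorname{Ent}(m_t|\psi)+\tfrac12I(t)\le C+o(1),\tag{5.5}$$
$$L^{-d}\operatorname{Ent}(m_t|\mu)+(1-K^{-1})I(t)\le L^{-d}\operatorname{Ent}(m_0|\mu)+o(1),\tag{5.6}$$
*where $C$ depends only on $C_1$, $T$ and $\xi$.*

*Proof.* We may compute as if $g>0$. Indeed, adding a small multiple of the stationary pair $(\mu,L^2\mu r)$ to $(m,q)$ does not increase $J$, and this multiple can afterwards be sent to zero.

Let $V=\sum_x\lambda_x\cdot\xi_x$ and $g^e(\eta)=g(\eta^e)$. The derivative of $\operatorname{Ent}(m_t|\psi)$ is $\sum q\nabla_e(\log g-V)$. Apply (5.4) with $K=2$, and symmetrize by reversibility. The derivative is then at most
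$$2J-L^2\sum_eE_\mu\bigl[r_e(\nabla_e\sqrt g)^2\bigr]+2L^2\sum_eE_\mu\Bigl[r_e\sqrt{gg^e}\,\bigl(\cosh\tfrac12\nabla_eV-1\bigr)\Bigr].$$
We have $E_\mu[r_e\sqrt{gg^e}]\le\|r_e\|_\infty$. So by (5.1) the last term is at most $CC_1L^d$. Since $\operatorname{Ent}(m_0|\psi)\le C_1L^d+o(L^d)$, this proves (5.5).

For (5.6), take $V=0$ and a general $K$, and put $\alpha=1/K$. After symmetrization, the last term of (5.4) is
$$-\frac{KL^2}2\sum_eE_\mu\bigl[r_e\nabla_e(g^\alpha)\nabla_e(g^{1-\alpha})\bigr].$$
The Cauchy–Schwarz inequality gives $\nabla_e(g^\alpha)\nabla_e(g^{1-\alpha})\ge4\alpha(1-\alpha)(\nabla_e\sqrt g)^2$, and (5.6) follows. ∎

For smooth $H$ and $\varphi$ with compact spatial support in $\Omega$, and a local function $f$, put
$$G_t=\sum_x\bigl(H(t,x/L)\cdot\xi_x+L^{-1}\varphi(t,x/L)\tau_xf\bigr).$$
Then $\nabla_eG$ is $O(1/L)$, and it vanishes except on $O(L^d)$ edges. By (5.4) with $y=\pm\nabla_eG$,
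$$\Bigl|\int\sum(q-k)\nabla_eG\,dt\Bigr|\le K\,o(L^d)+CL^d/K.$$
As $K$ is arbitrary, we may replace $q$ by $k$. Reversibility then gives, uniformly in $t_1,t_2$,
$$\bigl[m_t(G_t)\bigr]_{t_1}^{t_2}=\int_{t_1}^{t_2}\Bigl(m_t(\partial_tG)-\frac{L^2}2\sum_eE_\mu[r_e\nabla_eg\,\nabla_eG]\Bigr)dt+o(L^d).\tag{5.7}$$
In particular, for $H$ independent of time, (5.5) and the Cauchy–Schwarz inequality yield
$$\bigl|E_{\mathbb Q}\langle\Xi^L_{t_2}-\Xi^L_{t_1},H\rangle\bigr|\le C_H|t_2-t_1|^{1/2}+o(1).\tag{5.8}$$
The constant $C_H$ is the same for all admissible sequences.

### 5.2. Convergence of the Trajectory

We now choose $B'$. Enumerate the pairs $(t,j)$ with $t\in[0,T]$ rational. At stage $n$, partition the range of the first $n$ variables $\langle\Xi^L_t,H_j\rangle$ into a bounded number of cells of diameter $1/n$, and restrict the current event to its most likely cell. A diagonal argument gives a subsequence and admissible events $B''\subset B$ on which $\Xi^L_t$ converges uniformly to a limit $\rho_t$ for each rational $t$. By (5.8), $\rho$ extends to a weakly continuous path. It takes values in $\mathcal P$.

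We claim that $\operatorname{dist}(\Xi^L,\rho)\to0$ in probability given $B''$. Divide $[0,T]$ into intervals of length about $L^{-d-2}$. The number of jumps affecting $\Omega$ in one interval is dominated by a Poisson variable of bounded mean. The probability that it exceeds $\varepsilon L^d$ in some interval is therefore superexponentially small.

If the claim failed, a union bound would give $j$, $\varepsilon>0$, a sign, and deterministic grid times $t_L$ for which
$$B''\cap\bigl\{\pm\langle\Xi^L_{t_L}-\rho_{t_L},H_j\rangle>\varepsilon\bigr\}$$
is admissible along a subsequence. Applying (5.8) to these events, with a rational time close to a limit point of $t_L$, gives a contradiction.

We may thus take $B'=B''\cap\{\operatorname{dist}(\Xi^L,\rho)\le\varepsilon_L\}$, where $\varepsilon_L\to0$ slowly. From now on $\mathbb Q=\mathbb P(\cdot|B')$.

### 5.3. The Limiting Closed Form

For a finite set $\Lambda$ and $\zeta,\zeta'\in S^\Lambda$ of equal charge, define functions of $(t,u)\in[0,T]\times\Omega$ by
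$$g_L^\Lambda(\zeta)=\frac{m_t(\eta|_{\lfloor Lu\rfloor+\Lambda}=\zeta)}{\mu(\zeta)},\qquad\gamma_L^\Lambda(\zeta,\zeta')=L\bigl(g_L^\Lambda(\zeta')-g_L^\Lambda(\zeta)\bigr).$$
Suppose that $\Lambda$ contains the edges $e=(0,z)$ and the sites on which their rates depend. We use the convexity of $(\sqrt{A'}-\sqrt A)^2$ and the inequality $(A'-A)^2\le2(A+A')(\sqrt{A'}-\sqrt A)^2$. They give
$$\frac12\sum_{e=(0,z)}\int_0^t\!\!\int_\Omega\sum_\zeta\mu(\zeta)r_e(\zeta)\frac{2\gamma_L^\Lambda(\zeta,\zeta^e)^2}{g_L^\Lambda(\zeta)+g_L^\Lambda(\zeta^e)}\le I(t).\tag{5.9}$$

Each $g_L^\Lambda$ is bounded. By (5.5), (5.9) and irreducibility, each $\gamma_L^\Lambda$ is bounded in $L^2$. Pass to a subsequence along which they all converge weakly, to $g^\Lambda$ and $\gamma^\Lambda$. The limits are shift-invariant and compatible with averaging under $\mu$. Moreover $\gamma^\Lambda$ is additive, and $g^\Lambda(\zeta)$ depends only on the charge of $\zeta$.

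**Lemma 5.3.** *For almost every $(t,u)$, we have $g^\Lambda(\zeta)\mu(\zeta)=\mu_{\rho(t,u)}(\zeta)$.*

*Proof.* The measure with marginals $g^\Lambda\mu$ is exchangeable. By de Finetti's theorem it is a mixture of products of measures $y\nu$. The mixture average of $\prod_sy_s^{n_s}$ depends only on the size and the charge of $n$. Expanding the square shows that $(y^{\kappa^+}-y^{\kappa^-})^2$ has average zero for each $\kappa\in\mathbb K$. By Lemma 2.1 the measure equals $\int\mu_{\rho'}\,\alpha_{t,u}(d\rho')$ for some $\alpha_{t,u}$, whose mean is $\rho(t,u)$.

It remains to compute the second moment of $\alpha_{t,u}$. For $z\ne0$,
$$\bigl|m_t(\xi_x\cdot\xi_{x+z})-m_t(\xi_x\cdot\xi_{x+1_1})\bigr|\le CE_\mu\bigl|\nabla_{x+1_1,x+z}\,g_t\bigr|.$$
Write this exchange as $O(|z|)$ moves and use (5.5). The average of the right side over $t\le T$ and $x/L\in\Omega$ is then $O(|z|/L)$.

Now average over $z$ with a mollifier $\iota_\varepsilon$ at scale $\varepsilon L$, and integrate against a test function $\varphi$. Since $\Xi^L\to\rho$ on $B'$, we obtain
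$$\Bigl|\iint\varphi\Bigl(\int|\rho'|^2\alpha_{t,u}(d\rho')-\rho\cdot(\rho*\iota_\varepsilon)\Bigr)\Bigr|\le C\varepsilon.$$
Letting $\varepsilon\to0$ shows that $\alpha_{t,u}$ has variance zero. ∎

*Proof of Proposition 5.1.* The function $(\gamma,g)\mapsto\gamma^2/g$ is convex and lower semicontinuous, so (5.9) passes to the limit. In particular, $\gamma^\Lambda$ vanishes where $g^\Lambda$ does. On $S_\rho^\Lambda$ put $\omega^\Lambda=\gamma^\Lambda/g^\Lambda$. By Lemma 5.3, this family is compatible with averaging under $\mu_\rho$. Hence, for almost every $(t,u)$, it defines a closed form $\omega$ for $\mu_{\rho(t,u)}$, and
$$\int_0^t\!\!\int_\Omega\mathcal E_\rho(\omega)\le\liminf I(t).\tag{5.10}$$

Take $H$ and $\varphi$ in (5.7) compactly supported in $(0,T)\times\Omega$. Up to $O(1/L)$, the function $L\nabla_eG$ is the $e$-component of $\omega^{\nabla H}+\varphi\,\partial\Gamma_f$. In the limit,
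$$\iint\rho\cdot\partial_tH=\iint\mathcal E_\rho\bigl(\omega,\omega^{\nabla H}+\varphi\,\partial\Gamma_f\bigr).\tag{5.11}$$
Taking $H=0$ shows that $\omega$ is almost everywhere orthogonal to all exact forms. Passing to the limit in the identity
$$L\,m_t(\xi_{x+1_i}-\xi_x)=E_\mu\bigl[\xi_x\,L\nabla_{x,x+1_i}g_t\bigr]$$
gives $\nabla\rho=\mathfrak g(\omega)$.

By Proposition 4.1, $\omega$ is the orthogonal projection of a linear form $\omega^p$ onto the complement of the exact forms. Therefore
$$\mathfrak g(\omega)=\chi p,\qquad\mathcal E_\rho(\omega,\omega^a)=a\cdot\sigma p,\qquad\mathcal E_\rho(\omega)=p\cdot\sigma p.$$
Since $\omega^a=0$ when $\chi a=0$, we can choose $p$ measurably by applying the pseudo-inverse of $\chi(\rho)$ to $\nabla\rho$. Now (5.10) and (5.11) say that $\rho$ is a weak solution, and (5.5) gives (5.2).

In case (I), the entropy inequality for the functions $\sum_xH(x/N)\cdot\xi_x$ gives $\int\mathcal S(\rho_t)\le\liminf N^{-d}\operatorname{Ent}(m_t|\mu)$. Combining this with (5.10) and (5.6), and letting $K\to\infty$, proves (5.3). ∎

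## 6. Proof of the Main Theorems

In this section we first deduce the hydrodynamic limit. We then construct the model of Theorem 3.3 and follow it through successive scales.

### 6.1. Proof of the Hydrodynamic Limit

*Proof of Theorem 3.2.* A regular solution satisfies (4.7) by the chain rule. So (a) follows from Propositions 4.4, 4.7 and 4.8.

If (b) failed, the events in (b) would be admissible for some sequence of sizes and initial laws. Proposition 5.1 would give nonempty subevents on which $\Xi^N$ approaches a weak solution. This is a contradiction.

For (c), suppose that $\{\operatorname{dist}(\Xi^N,\bar\rho)>\varepsilon\}$ has probability at least $\varepsilon$ along a subsequence. The entropy hypothesis and the entropy inequality give $\varepsilon_N\to0$ such that, with probability tending to one,
$$\log\frac{m^N}{\psi^N}(\eta(0))\le\varepsilon_NN^d\qquad\text{and}\qquad\sum_j2^{-j}|\langle\Xi^N_0-\bar\rho_0,H_j\rangle|\le\varepsilon_N.$$
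Let $B$ be the intersection of these three events. Proposition 5.1 gives a weak solution $\rho$ with $\rho_0=\bar\rho_0$ and $\operatorname{dist}(\rho,\bar\rho)\ge\varepsilon$. Moreover,
$$\operatorname{Ent}(m_0|\mu)\le-\log\mathbb P(B')+\varepsilon_NN^d+m_0\Bigl(\log\frac{\psi^N}\mu\Bigr)=N^d\int\mathcal S(\bar\rho_0)+o(N^d).$$
So (5.3) implies (4.7), and Proposition 4.7 gives $\rho=\bar\rho$. This is a contradiction. ∎

### 6.2. A Model with Two Self-Similar Solutions

We now work in the setting of Theorem 3.3, where $\nu_\rho(s)=\frac14(1+\rho\cdot\xi(s))$. We write $\rho=(\alpha,w)\in\mathbb R\times\mathbb R^2$.

Let $U(y)=\frac12\operatorname{erf}(y/2)$, so that $U''+\frac y2U'=0$. Choose a smooth function $W\colon\mathbb R\to\mathbb R^2\setminus\{0\}$ with $\int W=0$ that is a constant vector times $\frac12\mp U$ for $\pm y\ge1$. This is possible because the curve may wind around the origin on $[-1,1]$. Since $\int yW'=-\int W=0$, the function
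$$\mathsf z(y)=-W'(y)-\int_{-\infty}^y\frac{y'}2W'(y')\,dy'$$
is supported in $[-1,1]$. For a small parameter $\delta>0$, put
$$\gamma^\pm(y)=(U(y),\pm\delta W(y)),\qquad\rho^\pm(t,u)=\gamma^\pm(u/\sqrt t).$$
Both $\rho^+$ and $\rho^-$ start from the step $(\frac12\operatorname{sgn}u,0,0)$. In this subsection and the next, constants are independent of $\delta$ and $R$ unless stated otherwise.

**Lemma 6.1.** *For small $\delta$ there is a smooth symmetric matrix function $K$ on $\mathcal P$, supported in a fixed compact subset of the interior, with the following properties. With $A=K\chi^{-1}$, both $\rho^\pm$ solve*
$$\partial_t\rho=\partial_u\bigl(\partial_u\rho+A(\rho)\partial_u\rho\bigr).\tag{6.1}$$
*Moreover $|A|\le C\delta$, and for all $y\in\mathbb R$ and $\rho\in\mathcal P$,*
$$|A(\rho)-A(\gamma^\pm(y))|\le C\delta|\rho-\gamma^\pm(y)|\quad\text{whenever }|\rho-\gamma^\pm(y)|\le c_0\delta.\tag{6.2}$$

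*Proof.* Equation (6.1) holds for $\rho^\pm$ provided that $K(\gamma^\pm)v=j$, where $v=\chi(\gamma^\pm)^{-1}(\gamma^\pm)'$ and $j=(0,\pm\delta\mathsf z)$. Since $U'>0$, the vector $v$ is bounded away from zero on $[-2,2]$. The symmetric matrix
$$K^\pm(y)=\frac{j\otimes v+v\otimes j}{|v|^2}-\frac{(j\cdot v)\,v\otimes v}{|v|^4}$$
sends $v$ to $j$. It vanishes for $|y|\ge1$, and its $C^1$ norm is $O(\delta)$.

Let $\zeta$ be a smooth cutoff on $\mathbb R^2$ that equals $1$ near the origin and vanishes outside the ball of radius $\min_{[-2,2]}|W|$. Define
$$K(\alpha,w)=\sum_\pm\zeta\bigl(\delta^{-1}w\mp W(y)\bigr)K^\pm(y),\qquad y=U^{-1}(\alpha),$$
for $|\alpha|<\frac12$, and $K=0$ otherwise. For $c_0$ small, we have $K(\alpha,w)=K^\pm(U^{-1}(\alpha))$ within distance $c_0\delta$ of the curve $\gamma^\pm$. All assertions follow. ∎

We next approximate the conductivity $\sigma_\infty=\chi+K$ by that of a particle system. A different way of realizing prescribed coefficients, for one component, is given in [Nah26].

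The six matrices $(\xi(s)-\xi(s'))^{\otimes2}$ form a basis of the symmetric $3\times3$ matrices, and $\chi$ has coefficients $\nu_\rho(s)\nu_\rho(s')$ in this basis. Hence
$$\sigma_\infty(\rho)=\sum_{\{s,s'\}}\mathsf c_{ss'}(\rho)\,\nu_\rho(s)\nu_\rho(s')\,(\xi(s)-\xi(s'))^{\otimes2},$$
with smooth functions $\mathsf c_{ss'}=\mathsf c_{s's}=1+O(\delta)$. Put $\mathsf c_{ss}=1$. On $Z=\{z\mid1\le|z|\le R\}$ we take the rates
$$r_{(x,y)}(\eta)=\kappa_R\,\mathsf c_{\eta_x\eta_y}\Bigl(\frac1R\sum_{i=1}^R\xi_{\max(x,y)+i}\Bigr),\qquad\kappa_R^{-1}=\sum_{z\in Z}z^2.\tag{6.3}$$
They are symmetric in $x,y$ and invariant under the exchange of $\eta_x$ and $\eta_y$, so they are reversible. The ratio of any two of them is $1+O(\delta)$.

**Lemma 6.2.** *For fixed $\delta$, there are $\varepsilon_R\to0$ such that $|a\cdot(\sigma-\sigma_\infty)a|\le\varepsilon_R\,a\cdot\chi a$ for all $a$ and all $\rho\in\mathcal P$.*

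*Proof.* The average in (6.3) is independent of $(\eta_x,\eta_y)$, and it converges to $\rho$ in $L^2$, uniformly in $\rho$. So $\mathcal E_\rho(\omega^a)=a\cdot\sigma_\infty a+o(1)\,a\cdot\chi a$. It remains to show that, uniformly in $f$,
$$|\mathcal E_\rho(\omega^a,\partial\Gamma_f)|\le o(1)\,(a\cdot\chi a)^{1/2}\mathcal E_\rho(\partial\Gamma_f)^{1/2}.$$
By the Cauchy–Schwarz inequality, we may replace the average in (6.3) by $\rho$ on the left side.

Decompose the antisymmetric function $\mathsf c_{ss'}(\rho)\,a\cdot(\xi(s)-\xi(s'))$ as $g_1(s)-g_1(s')+g_2(s,s')$. Here $g_2$ is antisymmetric and has mean zero in each variable, and $\|g_2\|^2\le C\,a\cdot\chi a$. The contribution of $g_1$ vanishes by shift invariance. What remains is $-\kappa_R\sum_{z\in Z}zk(z)$, where
$$k(z)=\sum_xE_\rho[g_2(\eta_0,\eta_z)\tau_xf]$$
is an odd function of $z\neq0$.

For $y\notin\{0,-z\}$ we have $k(y+z)-k(y)=E_\rho[g_2(\eta_{-y},\eta_0)\nabla_{0,z}\Gamma_f]$. The functions $g_2(\eta_{-y},\eta_0)$ are orthogonal. Bessel's inequality therefore gives
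$$\sum_{y\notin\{0,-z\}}(k(y+z)-k(y))^2\le\|g_2\|^2\|\nabla_{0,z}\Gamma_f\|^2.$$
Let $Z'=Z\cap[-R/2,R/2]$. The function $k$ has mean zero on $Z'$, and any two points of $Z'$ are within distance $R$. Each point of $Z$ is within distance $R$ of at least half of $Z'$. Consequently
$$\sum_{z\in Z}k(z)^2\le\frac CR\sum_{y,y'\in Z,\ |y-y'|\le R}(k(y)-k(y'))^2\le\frac CR\|g_2\|^2\sum_{z\in Z}\|\nabla_{0,z}\Gamma_f\|^2.$$
Hence
$$\Bigl|\kappa_R\sum_zzk(z)\Bigr|\le\Bigl(\kappa_R\sum_zk(z)^2\Bigr)^{1/2}\le CR^{-1/2}\|g_2\|\,\mathcal E_\rho(\partial\Gamma_f)^{1/2},$$
as required. ∎

For large $R$, every weak solution for the rates (6.3) therefore satisfies
$$\partial_t\rho=\partial_u\bigl(\partial_u\rho+A(\rho)\partial_u\rho+\mathfrak e\bigr),\qquad|\partial_u\rho|^2\le C\,p\cdot\sigma p,\qquad|\mathfrak e|^2\le C\varepsilon_R^2\,p\cdot\sigma p.\tag{6.4}$$

### 6.3. Proof of the Breakdown

We first show that a neighbourhood of each $\rho^\pm$ is mapped strictly into itself by the rescaling $\hat\rho(t,u)=\rho(16t,4u)$.

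For a large $M$, choose $\vartheta\in C_c^\infty(\mathbb R;[0,1])$ with
$$\vartheta=1\text{ on }[-M,M],\qquad|\vartheta'|\le1/M,\qquad|\vartheta(u/4)^2-\vartheta(u)^2|\le1/M.$$
A cutoff that varies slowly on a logarithmic scale has these properties. Let $\Omega=(-\ell,\ell)$ contain the $4$-neighbourhood of the support of $\vartheta(\cdot/4)$. Let $\iota$ be a mollifier supported in $[-1,1]$. For a path $\Xi$ define
$$X^\pm(\Xi)=\int_1^2\bigl\|\vartheta\cdot\bigl((\Xi_t-\rho^\pm_t)*\iota\bigr)\bigr\|_{L^2}^2\,dt.$$
This functional is continuous with respect to $\operatorname{dist}$. Put $\beta=\delta^3$.

**Lemma 6.3.** *Let $C_0$ be given. For every sufficiently small $\delta$, one can choose $M$, $\iota$ and $R$ so that the following holds. Let $\rho$ be a weak solution on $[1,32]\times\Omega$. Put $v=\rho-\rho^\pm$ and $Y(t)=\|\vartheta v_t\|_{L^2}^2$, and suppose that*
$$\sup_t\|v_t\|^2_{L^2(\Omega)}+\int_1^{32}\!\!\int_\Omega p\cdot\sigma p\le C_0.\tag{6.5}$$

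*(i) If $v_1=0$, then $X^\pm(\rho)<\beta$.*

*(ii) If $X^\pm(\rho)\le\beta$, then $Y\le3\beta$ on $[2,32]$ and $X^\pm(\hat\rho)<\beta$.*

*Proof.* Subtract (6.1) from (6.4) and test with $\vartheta^2v$. Since $|A|\le C\delta$, Young's inequality gives, for small $\delta$,
$$Y'\le-\tfrac12\|\partial_u(\vartheta v)\|^2+C\int\vartheta^2|A(\rho)-A(\rho^\pm)|^2|\partial_u\rho^\pm|^2+C\|\mathfrak e\|^2+C\|\vartheta'v\|^2.$$
In this proof all unmarked norms are those of $L^2(\Omega)$. By Lemma 6.1,
$$|A(\rho)-A(\rho^\pm)|^2\le C\delta^2|v|^2+C\delta^21_{\{|v|>c_0\delta\}}.$$
On $[-M,M]$, the last term is at most $C\delta^{-4}|\vartheta v|^6$. In one dimension, $\int|\vartheta v|^6\le CY^2\|\partial_u(\vartheta v)\|^2$. Hence
$$Y'\le-\bigl(\tfrac12-C\delta^{-4}Y^2\bigr)\|\partial_u(\vartheta v)\|^2+C\delta^2Y+e(t),$$
where
$$e(t)=C\|\mathfrak e\|^2+C\|\vartheta'v\|^2+C\int_{|u|>M}|\partial_u\rho^\pm|^2.$$

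By (6.4) and (6.5), we can take $M$ and $R$ so large that $\int_1^{32}e\le\beta/4$ and $C_0/M\le\beta/5$. As long as $Y\le4\beta$, we have $C\delta^{-4}Y^2\le\frac12$ for small $\delta$. Gronwall's lemma and the continuity of $Y$ then give
$$Y(t)\le\tfrac43\bigl(Y(t_0)+\tfrac14\beta\bigr)\quad\text{for }t_0\le t\le32,\qquad\text{provided that }Y(t_0)\le2\beta.\tag{6.6}$$

By (6.4) and (6.5), $\partial_uv$ is bounded in $L^2([1,32]\times\Omega)$. So we can choose $\iota$ so concentrated that removing the convolution changes $X^\pm(\rho)$ and $X^\pm(\hat\rho)$ by at most $\beta/20$.

In case (i), (6.6) gives $Y\le\beta/3$, which proves the claim. In case (ii), $Y(t_0)\le2\beta$ for some $t_0\in[1,2]$, so $Y\le3\beta$ on $[2,32]$. Since $\rho^\pm$ is invariant under the rescaling,
$$X^\pm(\hat\rho)\le\frac14\int_1^2\!\!\int\vartheta(u/4)^2|v(16t,u)|^2\,du\,dt+\frac\beta{20}\le\frac14\Bigl(3\beta+\frac{C_0}M\Bigr)+\frac\beta{20}<\beta.\qquad∎$$

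*Proof of Theorem 3.3.* Identify the discrete torus with $[-N/2,N/2)\cap\mathbb Z$. For a scale $L_*$, let $\mathbb P^\pm$ be the law of the process started from $\bigotimes_x\nu_{\gamma^\pm(x/L_*)}$. The profile $\gamma^\pm$ differs from the step by a function with Gaussian decay, and all densities stay in a fixed compact subset of the interior. Hence
$$\mathbb P^\pm\le e^{CL_*}\,\mathbb P.\tag{6.7}$$
For $L_*\le L\le N/(4\ell)$, define the shifted path $\tilde\Xi^L_t=\Xi^L_{t-(L_*/L)^2}$. Then $\tilde\Xi^{4L}$ is exactly the rescaling of $\tilde\Xi^L$. Let
$$G_L^\pm=\{X^\pm(\tilde\Xi^L)\le\beta\}.$$

*Step 1: the a priori bound.* Let $\psi$ be the product measure whose profile is the step, interpolated linearly within distance $L$ of each of its two jumps. The initial law of $\mathbb P^\pm$ is at most $e^{C_1L}\psi$. Since $\sum_zz^2\|r_{(0,z)}\|_\infty\le2$, condition (5.1) holds for large $L$. The constant $C_1$ is independent of $\delta$, $R$, $\ell$ and $L_*$.

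Apply Proposition 5.1 in case (II) with $T=32$, along a subsequence on which $L_*/L$ converges. It yields weak solutions that are limits of $\tilde\Xi^L$ on $[1,32]\times\Omega$. Let $\rho^\psi$ be the rescaled profile of $\psi$ on $\Omega$. The entropy inequality, Hoeffding's lemma and (5.2) give
$$\langle\rho_t-\rho^\psi,H\rangle\le C_2+C\|H\|_{L^2}^2\qquad\text{for all }H\in C_c^\infty(\Omega;\mathbb R^3).$$
Also $\|\rho^\psi-\rho_t^\pm\|_{L^2(\Omega)}\le C$ for $t\in[1,32]$. So all these limits satisfy (6.5) with a constant $C_0$ independent of $\delta$, $R$ and $\ell$. With this $C_0$ we fix $\delta$ small, and then $M$, $\ell$, $\iota$ and $R$ as in Lemma 6.3. Constants may now depend on these choices.

*Step 2: passing from one scale to the next.* There are $c>0$ and $L_0$ such that, whenever $L_0\le L_*\le L\le N/(4\ell)$,
$$\mathbb P^\pm(G^\pm_{L_*})\ge\tfrac34,\qquad\mathbb P^\pm(G^\pm_L\setminus G^\pm_{4L})\le e^{-cL}.\tag{6.8}$$
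Suppose that the first bound failed along a sequence with $L_*\to\infty$. Intersect the complement of $G^\pm_{L_*}$ with the event, of probability tending to one, that the initial empirical measure is close to $\rho_1^\pm$. Proposition 5.1 then gives a weak solution with $v_1=0$ and $X^\pm(\rho)\ge\beta$. This contradicts Lemma 6.3 (i).

If the second bound failed for all $c$ and $L_0$, the events $G_L^\pm\setminus G_{4L}^\pm$ would be admissible along a sequence with $L\to\infty$. We would obtain a weak solution with $X^\pm(\rho)\le\beta\le X^\pm(\hat\rho)$. This contradicts Lemma 6.3 (ii).

We enlarge $L_0$ so that $\sum_{j\ge0}e^{-c4^jL_0}\le\frac14$.

*Step 3: the macroscopic scale.* Fix $0<t\le2/(4\ell)^2$, and put $L=N\sqrt{t/2}$. For large $N$, choose $L_*=4^{-k}L\in[L_0,4L_0)$. Summing (6.8) over the scales $L_*,4L_*,\dots,L/4$ gives
$$\mathbb P^\pm(G_L^\pm)\ge\tfrac12.$$

Let $\tilde W(u)=W(u/\sqrt2)$ and $H_0=(0,\vartheta^2\tilde W)$. If a weak solution satisfies (6.5) and $X^\pm(\rho)\le\beta$, then Lemma 6.3 (ii) gives
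$$\pm\langle\rho_2,H_0\rangle\ge\delta\|\vartheta\tilde W\|_{L^2}^2-(3\delta^3)^{1/2}\|\vartheta\tilde W\|_{L^2}\ge2c_1$$
for some $c_1>0$. Here we use that $\delta$ was fixed small, and that $\|\vartheta\tilde W\|_{L^2}$ is bounded below independently of $M\ge1$.

The time shift $(L_*/L)^2$ now tends to zero. By Proposition 5.1, the events $G_L^\pm\cap\{\pm\langle\Xi^L_2,H_0\rangle<c_1\}$ have no admissible subsequence, so their probabilities tend to zero. Thus, for large $N$,
$$\mathbb P^\pm\bigl(\pm\langle\Xi^L_2,H_0\rangle\ge c_1\bigr)\ge\tfrac13.$$

Finally, $\langle\Xi^L_2,H_0\rangle=\langle\Xi^N_t,H\rangle$ for the smooth function $H(u)=(2/t)^{1/2}H_0((2/t)^{1/2}u)$ on $\mathbb T$. Since $L_*<4L_0$, (6.7) gives, for both signs and all large $N$,
$$\mathbb P\bigl(\pm\langle\Xi^N_t,H\rangle\ge c_1\bigr)\ge\tfrac13e^{-4CL_0}.$$
The last assertion of the theorem holds because $\delta$ can be taken arbitrarily small. ∎
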